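\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hk}{\hat{\kappa}}
\newcommand{\dlog}{d\log}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\pole}{pole}
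\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Characteristic cycle of a rank one sheaf\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula, valid in every dimension and every positive characteristic,
for the characteristic cycle of a rank one sheaf with clean ramification.
The cycle is the limit of the scaled graphs of the differential of a Witt vector defining the sheaf.
This limit lifts Kato's logarithmic characteristic cycle, which proves a conjecture of Yatagawa.
The formula also holds for a class of sheaves that are not clean.
\end{abstract}

\section*{Introduction}

The characteristic cycle of an \'etale sheaf on a smooth variety, constructed by Saito \cite{sa}
on Beilinson's singular support \cite{be}, governs Euler characteristics and
total dimensions of vanishing cycles.
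Its definition goes through vanishing cycles, and its recent microlocal
description \cite{sxy} goes through nearby cycles.
It is therefore a separate problem to compute it from equations for the sheaf.

Let $X$ be a smooth variety of dimension $d$ over a perfect field $k$ of characteristic $p>0$,
and let $j\colon U\to X$ be the complement of a divisor $D=\bigcup_{i\in I}D_i$
with simple normal crossings.
Let $\mf$ be a smooth sheaf of rank one on $U$, with coefficients in a finite field $\Lambda$
of characteristic $\neq p$, and let $\chi$ be its character.
Saito computed $CC(j_!\mf)$ where the ramification is non-degenerate, and hence in
codimension one \cite[Theorem 7.14]{sa}.
For $d=2$, Yatagawa \cite[Theorem 6.1]{ya1} identified $CC(j_!\mf)$ with a canonical lifting of
Kato's cycle $\Char^{\log}(X,U,\chi)$ \cite{ka}.
She conjectured that, for clean ramification in any dimension, $CC(j_!\mf)$ is rationally
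equivalent to the pull-back of Kato's cycle by $\tau_D\colon T^*X\to T^*X(\log D)$
\cite[Conjecture 3.13]{ya1}.
In \cite{ya2} she introduced partially logarithmic variants of Kato's cycle, and proved the equality
when the inverse image of the support has dimension $d$ and all its components have bases of
codimension $\le 2$.

We determine the cycle itself, with neither of these two assumptions.
Locally the $p$-part of $\chi$ is defined by a Witt vector $a=(a_{s-1},\ldots,a_0)$ whose poles are
bounded by the Swan conductor divisor. Put
\[
\omega=F^{s-1}da=\sum_{h=0}^{s-1}a_h^{p^h-1}da_h .
\]
Let $\omega^\sharp=\omega$ if $p\ne2$. If $p=2$, then $\omega^\sharp$ contains the additional term (\ref{sharp}).
Let $I_{\mathrm T}\subset I$ index the components along which $\chi$ is tame, and put
$D_J=\bigcap_{i\in J}D_i$.

\begin{thm}[Theorem \ref{main}]
\label{introA}
Assume that $(X,U,\chi)$ is clean or, more generally, almost clean (Definition \ref{defac}).
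Then there is an equality of cycles
\[
CC(j_!\mf)=(-1)^d\lim_{t\to0}\Bigl(t\omega^\sharp+\sum_{J\subset I_{\mathrm T}}[T^*_{D_J}X]\Bigr).
\]
\end{thm}

\noindent
Here the conormal bundles are translated by $t\omega^\sharp$ outside the wild components, and the limit
is taken in $T^*X$. We denote the right hand side by $\Char^K(X,U,\chi)$.
It is computed by a single blow-up. Suppose for instance that $p\neq2$ and $I_{\mathrm T}=\emptyset$.
Near $D$, let $Y$ be the normalized blow-up of the fractional ideal generated by the coefficients of $\omega$,
let $E$ be the polar divisor of $\omega$ on $Y$, and let $L\subset T^*X\times_XY$ be the line
bundle spanned by $\omega$. Then $(-1)^dCC(j_!\mf)$ is the sum of the zero section and
the push-forward of $[L\times_YE]$.

\begin{thm}[Corollary \ref{corconj}]
\label{introB}
Yatagawa's conjecture holds in every dimension. That is, if $(X,U,\chi)$ is clean and
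$SS^{\log}(X,U,\chi)$ is the support of Kato's cycle, then
\[
CC(j_!\mf)=\tau_D^!\Char^{\log}(X,U,\chi)\quad\text{in }CH_d\bigl(\tau_D^{-1}(SS^{\log}(X,U,\chi))\bigr).
\]
\end{thm}

We also remove the codimension assumption from the main theorem of \cite{ya2},
as was expected there (Corollary \ref{corpartial}).

Almost cleanliness allows, besides clean points, all points at which $\omega$ keeps somewhat
more than half of its expected pole order along every valuation.
Finitely many further points can be allowed if they are resolved by a modification (Corollary \ref{corfinite}).
On a surface this covers every rank one sheaf.
For $d\ge3$ we do not obtain a formula for every rank one sheaf, and two natural extensions are false.
In general $CC(j_!\mf)$ is determined neither by the characteristic cycle on a clean model
(Example \ref{exmodel}) nor by $\omega$ and the Swan conductor divisor (Example \ref{exomega}).

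In characteristic zero, limits of graphs compute characteristic cycles of $\mathcal D$-modules, by
work of Ginsburg \cite{gi} and, for exponential twists, of Kudomi and Takeuchi \cite{kt}.
These results suggest the shape of Theorem \ref{introA}.

The proof runs as follows. Let $\varphi$ be a function with an isolated characteristic point.
By Laumon's local Fourier transform \cite{la}, the total dimension of its vanishing cycles is, up to sign, the rank of the nearby cycles
at $t=0$ of the twist of $j_!\mf$ by the Artin-Schreier sheaf of $-\varphi/t$.
The same deformation is basic in Abe's work \cite{abe}.
We introduce a second parameter $\ep$ by multiplying the Witt vector of this twist by $[1/\ep]$.
The resulting family over the $(\ep,t)$-plane is locally acyclic outside a quasi-finite subset.
To see this we use dilatations, in the manner of Abbes and Saito \cite{as1,as2},
but over a possibly singular blow-up.
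We can then move $\ep$ from $1$ to $0$, where the nearby cycles count the zeros of $t\omega-d\varphi$.
The argument is local and does not use the case of surfaces.

Section \ref{scc} collects facts on characteristic cycles and nearby cycles.
Almost cleanliness is introduced in Section \ref{sram}.
In Section \ref{slift} we construct $\Char^K(X,U,\chi)$ and show that it lifts Kato's cycle.
Section \ref{sla} contains the criterion for local acyclicity and a stationary phase formula for Witt vectors.
The main theorem, its corollaries and the examples are in Section \ref{smain}.

\tableofcontents

\section{Characteristic cycle}
\label{scc}

Throughout, $X$ is smooth, separated, of finite type and purely of dimension $d$ over $k$.
For a constructible complex $\mk$ on $X$, the singular support $SS(\mk)\subset T^*X$ is a closed
conical subset purely of dimension $d$, and $CC(\mk)$ is a cycle supported on it.
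Suppose that $k$ is algebraically closed and that the section $d\varphi$ meets $SS(\mk)$ at most over a closed point $x$.
Then the Milnor formula \cite[Theorem 5.9]{sa} states that
\begin{equation}
\label{milnor}
-\dimtot\phi_x(\mk,\varphi)=(CC(\mk),d\varphi)_{T^*X,x}.
\end{equation}
The cycle $CC(\mk)$ is local on $X$, additive in $\mk$, and unchanged by passing to $\bar k$ or
enlarging $\Lambda$.
For a closed immersion $i\colon W\to X$ of smooth schemes we have $CC(i_*\mk)=i_\circ CC(\mk)$,
where $i_\circ$ is the flat pull-back by $T^*X\times_XW\to T^*W$ \cite[Lemma 5.13]{sa}.
For $\mf$ as in the introduction, $CC(j_!\mf)$ depends only on the $p$-part of $\chi$
\cite[Theorem 0.1]{sy}, and its support is $SS(j_!\mf)$ \cite[Lemma 1.7]{ya1}.

In the rest of this section $k$ is algebraically closed.

\begin{lem}
\label{test}
Let $C\subset T^*X$ be closed of dimension $\le d$, and let $\xi\in T^*_xX$ be a closed point.
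Near $x$ there is a function $\varphi$ such that $\varphi(x)=0$, $d\varphi(x)=\xi$, and
$d\varphi(y)\notin C$ for $y\ne x$.
\end{lem}

\begin{proof}
Take \'etale coordinates $x_1,\ldots,x_d$ whose only common zero is $x$.
Let $B$ be the affine space of polynomials of degree $\le3$ in them with constant term $0$ and linear part $\xi$.
If $x_i(y)\ne0$, then the differentials at $y$ of the polynomials $x_i^2(x_l-x_l(y))$ span $T^*_yX$.
Hence $(y,\varphi)\mapsto d\varphi(y)$ is a smooth morphism $(X-\{x\})\times B\to T^*X$.
The inverse image of $C$ has dimension $\le\dim B$, so its general fiber over $B$ is finite.
\end{proof}

Let $S$ be smooth and connected over $k$, let $\cX\to S$ be of finite type, and let $\mk$ be a constructible
complex on $\cX$. For a geometric point $z$ of $\cX$ over $\sigma\in S$ and a geometric point $b$ of $S_{(\sigma)}$, let
$N(z,b)$ be the Euler characteristic of $R\Gamma(\cX_{(z)}\times_{S_{(\sigma)}}b,\mk)$.
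We write $N(z)$ for its value at a geometric generic point $\eta$.

\begin{prop}
\label{conserve}
Assume that $\cX\to S$ is universally locally acyclic relatively to $\mk$ outside a closed subset
$\Sigma$ which is quasi-finite over $S$.
\begin{enumerate}
\item If the fiber $\Sigma_b$ is empty, then $N(z)=N(z,b)$.
\item If $\mk$ vanishes on $\cX_b$, then $N(z)=\sum N(z')$, where $z'$ runs over
$\Sigma_{(z)}\times_{S_{(\sigma)}}b$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Proposition 6.1]{or} and \cite[Proposition 2.8]{sa}, the nearby cycles complex $R\Psi\mk$ is constructible
and commutes with every base change, and there is a distinguished triangle
\[
R\Psi\mk_{z\leftarrow b}\to R\Psi\mk_{z\leftarrow\eta}\to\bigoplus_{z'}R\Phi\mk_{z'\leftarrow\eta}\to .
\]
By base change, the first term is $R\Gamma(\cX_{(z)}\times_{S_{(\sigma)}}b,\mk)$. Both assertions follow.
\end{proof}

We enlarge $\Lambda$ so that it contains the $p$-th roots of unity, and write $\ml(f)$ for the Artin-Schreier sheaf of a function $f$.
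The next lemma is a known consequence of \cite{la}; compare the introduction of \cite{abe}.

\begin{lem}
\label{laumon}
Let $\mk$, $\varphi$ and $x$ be as in (\ref{milnor}), with $\varphi(x)=0$.
For the extension by zero of $\mk\otimes\ml(-\varphi/t)$ to $X\times\A^1$, over the $t$-line, we have
$N((x,0))=(CC(\mk),d\varphi)_{T^*X,x}$.
\end{lem}

\begin{proof}
Let $M$ be the direct image of $\mk$ by $\varphi\colon X_{(x)}\to\A^1_{(0)}$.
By the result just quoted, $M$ is constructible and commutes with base change.
By the projection formula, $N((x,0))$ is therefore the Euler characteristic of the nearby cycles of
$M\otimes\ml(-y/t)$ at the origin of the $(y,t)$-plane.
A sheaf of dimension one supported at $y=0$ contributes $1$.
The extension by zero of a Galois representation $G$ contributes $-\dimtot G$, because its
nearby cycles are concentrated in degree $1$ and form the local Fourier transform, of rank
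$\dim G+\mathrm{Sw}\,G$ \cite[Proposition 2.4.2.2, Th\'eor\`eme 2.4.3]{la}.
(For finite coefficients, lift $G$ to a virtual $\ell$-adic representation of a finite quotient.)
Thus $N((x,0))=\dim M_0-\dimtot M_{\bar\eta}=-\dimtot\phi_x(\mk,\varphi)$, and (\ref{milnor}) applies.
\end{proof}

\section{Ramification theory}
\label{sram}

\subsection{Witt vectors and logarithmic characteristic cycles}

Fix $s\ge2$ such that $p^s$ kills the $p$-part of $\chi$, and put $q=p^{s-1}$.
We write Witt vectors as $a=(a_{s-1},\ldots,a_0)=\sum_hV^{s-1-h}[a_h]$ and put
$\omega(a)=\sum_ha_h^{p^h-1}da_h$.
This map is additive, it kills the image of the Frobenius $F$, and $\omega([c]a)=c^q\omega(a)$ for a constant $c$.
After enlarging $\Lambda$ we fix a faithful character $\mathbf Z/p^s\to\Lambda^\times$, and denote by
$\ml(a)$ the Artin-Schreier-Witt sheaf of $a$. Thus $\ml(f)=\ml(V^{s-1}[f])$.

Let $Z$ be the union of the components of $D$ along which $\chi$ is wild, and let
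$R=\sum n_iD_i$ be an effective divisor with support $Z$.
We say that $a$ is \emph{bounded by} $R$ if each $a_h$ is a section of $\mo_X(\lfloor R/p^h\rfloor)$.
Then $\omega=\omega(a)$ is a section of $\Omega^1_X(\log Z)(R)$.
Locally we use \'etale coordinates $x_1,\ldots,x_d$ such that the components of $Z$ are $D_i=(x_i=0)$ for $i\le r$,
and we write $x^n=\prod_{i\le r}x_i^{n_i}$.

For a reduced scheme $W$ of finite type over $k$, let $W^\sharp\to W$ be the Frobenius covering $W^{1/2}\to W$ if $p=2$,
and the identity otherwise. Over $(X-Z)^\sharp$ we put
\begin{equation}
\label{sharp}
\omega^\sharp=\omega+\omega',\qquad
\omega'=\begin{cases}\sum_{i:\,n_i=2}\sqrt{a_0}\,\dlog x_i&(p=2),\\ 0&(p\ne2).\end{cases}
\end{equation}
Here and below, a form over an $X$-scheme means a section of the pull-back of $T^*X$.
A cycle constructed over $W^\sharp$ is always pushed forward and divided by $\deg(W^\sharp/W)$.
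This changes nothing if the construction is already defined over $W$.
We call $D_i$ \emph{exceptional} if $p=n_i=2$ and $a_1$ has no pole along $D_i$.

We recall the following from \cite[Section 2]{ya1} and \cite{ya2}.
Locally on $X$, the $p$-part of $\chi$ is defined by a Witt vector $a$ bounded by the Swan conductor divisor
$R_\chi=\sum\mathrm{sw}_iD_i$.
The total dimension $\mathrm{dt}_i$ along a wild component is $\mathrm{sw}_i+1$ or $\mathrm{sw}_i$,
and the latter requires $p\mid\mathrm{sw}_i$.
The component is exceptional if and only if $p=\mathrm{sw}_i=\mathrm{dt}_i=2$.
Let $D'$ be a union of components of $D$ containing all the tame ones, and put
\[
R'=\sum r_iD_i=\sum_{D_i\subset D'}\mathrm{sw}_iD_i+\sum_{D_i\not\subset D'}\mathrm{dt}_iD_i .
\]
Then $\omega^\sharp$ is a section of $\Omega^1_X(\log D')(R')$ over $X^\sharp$.
Its restriction to $Z^\sharp$ does not depend on the choices and is, up to sign,
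the log-$D'$-characteristic form.
If this restriction vanishes nowhere, then $(X,U,\chi)$ is called \emph{log-$D'$-clean}.
In that case it spans a line bundle $L_i$ over $D_i^\sharp$ for each $D_i\subset Z$, and
\[
\Char^{\log}_{D'}(X,U,\chi)=(-1)^d\Bigl([T^*_XX(\log D')]+\sum_{D_i\subset Z}r_i[L_i]\Bigr)
\]
is a cycle on $T^*X(\log D')$. We denote its support by $SS^{\log}_{D'}(X,U,\chi)$.
For $D'=D$ these are Kato's refined Swan conductor, cleanliness and logarithmic characteristic cycle,
and we omit $D'$.

\subsection{Almost cleanliness}

For $D_i\subset Z$, put $e_i=2$ if $p\mid n_i$ and $e_i=1$ otherwise. Thus $e_i\le n_i$.
For $z\in Z$, let $I_z$ index the components of $Z$ through $z$.
If $v$ is a valuation of the function field whose ring dominates $\mo_{X,z}$, we put
$\pole_v(\sum\omega_ldx_l)=-\min_lv(\omega_l)$. The value of $v$ on a divisor is its value on a local equation.

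\begin{defn}
\label{defac}
Let $a$ be bounded by $R$. If $D=Z$, we call $(a,R)$ \emph{almost clean} when each point $z\in Z$
satisfies at least one of the following conditions.
\begin{itemize}
\item[(A)] $2\pole_v(\omega)>v(R+e_iD_i)$ for all $v$ as above and all $i\in I_z$.
\item[(B)] As a section of $\Omega^1_X(\log Z)(R)$, the form $\omega$ does not vanish at $z$.
\item[(C)] $I_z=\{i\}$, the component $D_i$ is exceptional, and $\omega^\sharp$ does not vanish at $z$
as a section of $\Omega^1_X(R)$.
\end{itemize}
In general we require this for the restriction of $(a,R)$ to $D_J$ for every $J\subset I_{\mathrm T}$, including
$D_\emptyset=X$. We call $(X,U,\chi)$ \emph{almost clean} if the $p$-part of $\chi$ is
locally defined by an almost clean pair.
\end{defn}

\begin{prop}
\label{cleanac}
Assume that $(X,U,\chi)$ is log-$D'$-clean, and let $a$ be a Witt vector bounded by $R_\chi$ defining the $p$-part of $\chi$.
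Then $(a,R_\chi)$ is almost clean.
If $D'$ contains every exceptional component, then \textup{(A)} or \textup{(B)} holds at each point of each $D_J\cap Z$.
\end{prop}

\begin{proof}
Let $D''$ be the union of the wild components of $D'$. Then $\omega^\sharp$ is a section of $\Omega^1_X(\log D'')(R')$.
The map $\Omega^1_X(\log D'')|_{D_J}\to\Omega^1_X(\log D')|_{D_J}$ factors through $\Omega^1_{D_J}(\log D'')$.
Hence $\omega^\sharp|_{D_J}$ is nonzero at each $z\in D_J\cap Z$ as a section of $\Omega^1_{D_J}(\log D'')(R')$.
We work on $D_J$.

Suppose that, near $z$, the divisor $R'$ is not of the form $e_iD_i$.
Then $\omega'$ vanishes at $z$ as a section of this bundle, so $\pole_v(\omega)\ge v(R')$.
Since $2R'-R_\chi-e_iD_i\ge R'-e_iD_i$ and $v(R'-e_iD_i)>0$, condition (A) holds.

Otherwise $R'=R_\chi=e_iD_i$ near $z$. If $D_i\subset D'$, then $\omega'$ again vanishes at $z$, and (B) holds.
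If $D_i\not\subset D'$, then $\mathrm{dt}_i=\mathrm{sw}_i\le2$. So $D_i$ is exceptional and (C) holds.
\end{proof}

\begin{lem}
\label{lowcond}
Assume $D=Z$, and let $z$ satisfy \textup{(B)} but not \textup{(A)}.
Then $I_z=\{i\}$, and either $n_i=1$ or $p=n_i=2$.
Put $w=x_i^{n_i}a_0$ and $u=x_ia_{n_i-1}$. Then $u(z)=0$, the covectors $dx_i$ and $dw$ span a plane
$\Pi_z\subset T^*_zX$, and
\begin{equation}
\label{low}
x_i^{n_i}\omega\equiv dw-u^{n_i}\dlog x_i\mod\mathfrak m_z\Omega^1_{X,z}.
\end{equation}
If $D_i$ is exceptional, then $z$ satisfies \textup{(C)}. Otherwise $z$ has codimension $\ge2$.
\end{lem}

\begin{proof}
By (B) we have $\pole_v(\omega)\ge v(R)$. As (A) fails, $R=e_iD_i$ near $z$ for some $i$.
Modulo $x_i\Omega^1_X$, the form $x_i^{n_i}\omega$ equals $dw-u\,\dlog x_i$ if $n_i=1$, and
$dw+u\,du-u^2\dlog x_i$ if $p=n_i=2$.
If $u(z)\ne0$, then $\pole_v(\omega)=(n_i+1)v(x_i)$ and (A) holds.
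So $u(z)=0$, which gives (\ref{low}), and (B) says that $dx_i\wedge dw\neq0$ at $z$.
If $D_i$ is exceptional, this implies (C).
Otherwise $u|_{D_i}\ne0$: this holds by definition if $n_i=2$, and because $u=w$ if $n_i=1$.
\end{proof}

\section{Canonical lifting of logarithmic characteristic cycle}
\label{slift}

\subsection{Limit of graphs}

Let $T$ be smooth over $X$, and let $\theta$ be a form over $T^\sharp$ which is regular outside $Z$.
Let $\Gamma(\theta)$ be the cycle on $(T^*X\times_XT)\times\A^1$ obtained as the closure of the graph
$\{(t\theta(x),t)\}$, where $x$ lies outside $Z$.
Let $\Lim(\theta)$ be its intersection with the divisor $t=0$.

\begin{defn}
\label{deflift}
For an almost clean pair defining the $p$-part of $\chi$, we put
\[
\Char^K(X,U,\chi)=(-1)^d\sum_{J\subset I_{\mathrm T}}i_{J\circ}\Lim(\omega^\sharp|_{D_J}),
\]
where $i_J\colon D_J\to X$ is the immersion and the $J$-th limit is taken in $T^*D_J$.
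\end{defn}

This is the limit in Theorem \ref{introA}, since $t\omega^\sharp+T^*_{D_J}X$ is the inverse image of the graph of
$t\omega^\sharp|_{D_J}$.
By Theorem \ref{main}, whose proof does not use Subsection \ref{sscomp}, these local cycles are integral and
independent of the choices. They therefore glue.

For the rest of this subsection assume that $D=Z$ and that $(a,R)$ is almost clean. We work near a point satisfying (A) or (B).
Let $\nu\colon Y\to X$ be the normalized blow-up of the fractional ideal $(\omega_1,\ldots,\omega_d)$.
This ideal generates $\mo_Y(E)$ for a Cartier divisor $E=\sum_bm_bE_b$.
If $\rho$ is a local equation of $E$, then $\rho\omega$ is a regular, nowhere vanishing form over $Y$.
Consider the functions
\begin{equation}
\label{adapted}
\rho^2/(x^nx_i^{e_i})\qquad(1\le i\le r).
\end{equation}
Since $Y$ is normal, they are regular and vanish at all points above a point satisfying (A).
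Above a point satisfying (B), the function $\rho/x^n$ is regular, and hence so are the functions (\ref{adapted}).
After shrinking $X$, they are regular on all of $Y$; we then call $X$ \emph{adapted}.
In this case $E$ is effective with support $\nu^{-1}(Z)$, the form $\omega$ has no zero on $U$,
and $\nu$ is an isomorphism over $U$.

Put $\mn=\Omega^1_X(\log Z)(\lfloor R/p\rfloor)$.
Let $T$ be open in $X\times\A^m$, with projection $\pi\colon T\to X$.
A \emph{perturbation} is an $\mo_{T^\sharp}$-linear combination $\theta$ of $\omega'$ and sections of $\mn$.

\begin{lem}
\label{perturb}
Let $X$ be adapted and let $\theta$ be a perturbation.
\begin{enumerate}
\item The form $\rho\theta$ is regular, and it vanishes above the points satisfying \textup{(A)}.
The form $\rho(\omega+\theta)$ has no zero above the points satisfying \textup{(A)} or \textup{(B)}.
\item Assume that $\rho(\omega+\theta)$ has no zero above $Z$, and let $L_b(\theta)$ be the line bundle
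which it spans over $(E_b\times_XT)^\sharp$. Then
\[
\Lim(\omega+\theta)=\pi^*[T^*_XX]+\sum_bm_b[L_b(\theta)],
\]
where $[L_b(\theta)]$ denotes the push-forward to $T^*X\times_XT$.
\item Assume further that $E_b$ is not the proper transform of an exceptional component.
Then $[L_b(\theta)]=[L_b(0)]$. The image of $L_b(\theta)$ lies in $C_b\times_XT$ for a closed conical subset
$C_b\subset T^*X$ of dimension $\le d$ which is independent of $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $2\lfloor n_i/p\rfloor+2\le n_i+e_i$.
Hence the squares of the coefficients of $\rho\omega'$, and of $\rho$ times the standard basis of $\mn$,
are multiples of the functions (\ref{adapted}). This gives the first assertion by normality, and the second at points satisfying (A).

Let $z$ satisfy (B) but not (A), and use the notation of Lemma \ref{lowcond}.
At $z$ we have $x_i^{n_i}\theta=c\,dx_i$, where $c$ is a function on the fiber of $T^\sharp$.
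By (\ref{low}), above $z$ the covector $\rho\omega$ lies in $\Pi_z$, and its coefficient of $dw$ is $\rho/x_i^{n_i}$.
So $\rho(\omega+\theta)$ is the image of $\rho\omega$ under the automorphism
\begin{equation}
\label{shear}
dx_i\mapsto dx_i,\qquad dw\mapsto dw+c\,dx_i
\end{equation}
of the pull-back of $\Pi_z$. In particular it is nonzero.

(ii) Map the total space of $\mo(-E)$ over $(Y\times_XT)^\sharp$ to $(T^*X\times_XT)\times\A^1$ by
$\zeta\rho\mapsto(\zeta\rho(\omega+\theta),\zeta\rho)$.
This map is proper, because $\rho(\omega+\theta)$ and $\rho$ have no common zero, and over $U$ it parametrizes the graph.
The pull-back of the divisor $t=0$ is the sum of the zero section and the inverse image of $E$.
Now apply the projection formula.

(iii) Let $z$ be the generic point of $\nu(E_b)$. If $z$ satisfies (A), then $L_b(\theta)=L_b(0)$ by (i),
and we let $C_b$ be the image in $T^*X$ of the line bundle over $E_b$ spanned by $\rho\omega$.

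Suppose that $z$ satisfies (C). Near $z$ the form $x_i^2\omega$ is regular, and so is $\rho/x_i^2$ by (\ref{adapted}).
Thus $x_i^2\omega$ has no zero and $\nu$ is an isomorphism near $z$. This case has been excluded.

In the remaining case $z$ has codimension $\ge2$ by Lemma \ref{lowcond}. Let $C_b$ be the closure of $\Pi_z$.
Both cycles vanish if $\dim C_b<d$. Otherwise both are multiples of $\pi^*[C_b]$, and the multiplicities
agree because (\ref{shear}) is an automorphism.
\end{proof}

\subsection{Comparison with the logarithmic cycle}
\label{sscomp}

Let $\tau_{D'}\colon T^*X\to T^*X(\log D')$ be the canonical morphism, and let $\tau_{D'}^!$ be its Gysin map
\cite[6.6]{fu}.

\begin{thm}
\label{lifting}
Assume that $(X,U,\chi)$ is log-$D'$-clean, and put $C=\tau_{D'}^{-1}(SS^{\log}_{D'}(X,U,\chi))$.
Then $\Char^K(X,U,\chi)$ is supported on $C$.
If $\dim C=d$, or if $D'$ contains every exceptional component, then
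\[
\Char^K(X,U,\chi)=\tau_{D'}^!\Char^{\log}_{D'}(X,U,\chi)\quad\text{in }CH_d(C).
\]
\end{thm}

\begin{proof}
Let $\pi\colon T\to X$ be smooth. Let $\theta$ be a form over $T^\sharp$, regular outside $Z$, which is a section of
$\Omega^1_X(\log D')(R')$ and, as such, agrees with $\omega^\sharp$ along $Z$. We claim that
\begin{equation}
\label{special}
\pi^*\tau_{D'}^!\Char^{\log}_{D'}(X,U,\chi)=(-1)^d\sum_Ji_{J\circ}\Lim(\theta|_{D_J})
\end{equation}
in $CH_*(C\times_XT)\otimes\mathbf Q$, and in $CH_*(C\times_XT)$ if $\theta$ is defined over $T$.

Work over $T^\sharp$, or over $T$ in the second case.
As in Lemma \ref{perturb} (ii), the closure $M$ of the graph of $t\theta$ in the logarithmic bundle is the total space of $\mo(-R')$.
Its fiber at $t=0$ is the pull-back of $(-1)^d\Char^{\log}_{D'}(X,U,\chi)$, and $t$ vanishes at every point of $M$ above $Z$.
Outside $Z$, translation by $-t\theta$ carries $\tau_{D'}^{-1}(M)$ to the complete intersection defined by
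$x_i\xi_i=0$ for the tame components and $\xi_l=0$ for the other coordinates.
Its cycle is $\sum_J[T^*_{D_J}X]$.
By the localization sequence, $\tau_{D'}^![M]$ therefore differs from $\sum_Ji_{J\circ}\Gamma(\theta|_{D_J})$
by a class supported on $t=0$.
The Gysin map of the principal divisor $t=0$ kills such a class and commutes with $\tau_{D'}^!$
\cite[Proposition 2.6, Theorem 6.4]{fu}.
This proves (\ref{special}), and shows that its right hand side is supported on $C\times_XT$.

Taking $T$ open in $X$ and $\theta=\omega^\sharp$ gives the assertion on the support.
It also gives the equality when $\dim C=d$, since this is then an equality of cycles and can be checked locally.

Now assume that $D'$ contains every exceptional component, and put $R=R_\chi$.
Two local choices of $a$ differ locally by $(F-1)a'$, and comparing pole orders shows that $a'$ is bounded by $\lfloor R/p\rfloor$.
Their forms thus differ by a section of $\mn$.
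Hence the cosets $\omega+\mn$ glue to an $\mn$-torsor $\pi\colon T\to X$, which carries a tautological form $\omega_T$.
We have $\lfloor n_i/p\rfloor\le r_i-1$ for the wild $D_i\subset D'$, and $\lfloor n_i/p\rfloor+1\le r_i-1$ for $D_i\not\subset D'$,
since the latter components are not exceptional.
So the sections of $\mn$ vanish along $Z$ in $\Omega^1_X(\log D')(R')$. So does $\omega'$, by the proof of Proposition \ref{cleanac}.
Thus (\ref{special}) holds integrally for $\omega_T$.

Consider the locally defined form $\omega_T+\lambda(\omega^\sharp-\omega_T)$ over $(T\times\A^1)^\sharp$.
On each $D_J$ it differs from $\omega$ by a perturbation, and Lemma \ref{perturb} applies by Proposition \ref{cleanac}.
It follows that $\Lim(\omega_T|_{D_J})$ and $\pi^*\Lim(\omega^\sharp|_{D_J})$ have the same terms, except for
those belonging to the components which are exceptional for $a|_{D_J}$.
For such a component the two terms are the fibers at $\lambda=0,1$ of the cycle $2[L_b]$ over $T\times\A^1$.
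The generic line of $L_b$ is determined by $\omega_T$ and the characteristic form of the restricted character,
so this cycle is globally defined.
The line is defined over an extension of degree $\le2$, so the cycle is integral.
By the first step it is supported on $(C\times_XT)\times\A^1$. Hence the two terms are rationally equivalent.

The asserted equality therefore holds after applying $\pi^*$.
Finally $\pi^*$ is injective. Indeed, $T$ is the complement of a relative hyperplane in a projective bundle over $X$,
and the projective bundle formula and the localization sequence apply as in \cite[Theorem 3.3]{fu}.
\end{proof}

\section{Local acyclicity of Artin-Schreier-Witt sheaves}
\label{sla}

In this section $k$ is algebraically closed.
Universal local acyclicity \emph{at a point} $z$ means local acyclicity at all geometric points above $z$, after every base change.

\begin{lem}
\label{retract}
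Let $\cX\to S$ be a morphism of schemes of finite type over $k$, let $\mk$ be the extension by zero of a smooth sheaf on an open subscheme $\cU$,
and let $z\in\cX-\cU$.
Let $\beta\colon\cY\to\cX$ be proper and an isomorphism over $\cU$.
Let $\pi\colon P\to\cY$ be smooth with a section $e$, and let $m\colon P\to\cX$ be an $S$-morphism with $me=\beta$.
Write $P_z\to\cY_z$ for the fibers of $\beta\pi$ and $\beta$ at $z$, and assume the following.
\begin{enumerate}
\item $m$ and $\beta\pi$ agree on a closed subscheme containing the set $P_z$.
\item $m^*\mk\simeq\pi^*\beta^*\mk\otimes\mh$ for a smooth sheaf $\mh$ on $P$.
\item $P_z\to\cY_z$ is a vector bundle. Locally on $\cY_z$ and after a finite radicial surjective base change,
$\mh|_{P_z}$ is the Artin-Schreier sheaf of a nowhere vanishing linear form.
\end{enumerate}
Then $\cX\to S$ is universally locally acyclic at $z$ relatively to $\mk$.
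\end{lem}

\begin{proof}
The assumptions are stable under base change.
We may therefore take $z$ geometric and replace $S$ by its strict localization.
Fix a geometric point $b$ of $S$. For an $S$-scheme $W$ put $\Psi=R\iota_*\iota^*$, where $\iota\colon W\times_Sb\to W$.
As $\mk_z=0$, we have to show that $(\Psi\mk)_z=0$.
By (i), pull-back by $m$ and by $e$ gives morphisms
\[
(\Psi\mk)_z\to R\Gamma(P_z,\Psi m^*\mk)\to R\Gamma(\cY_z,\Psi\beta^*\mk).
\]
Their composite is an isomorphism, by proper base change and $R\beta_*\beta^*\mk=\mk$.
By (ii) and smooth base change, $\Psi m^*\mk\simeq\pi^*\Psi\beta^*\mk\otimes\mh$.
Locally on the base, we can take the linear form in (iii) as a coordinate $v$ on $P_z$.
Since $R\Gamma(\A^1,\ml(v))=0$, the K\"unneth formula shows that the direct image to $\cY_z$ of
$(\Psi m^*\mk)|_{P_z}$ is zero. So the middle term vanishes, and with it the first.
\end{proof}

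Let $X$ have \'etale coordinates $x_1,\ldots,x_d$.
Let $S$ be smooth and connected, with nonzero functions $\ep$ and $t$.
Put $\cX=X\times S$, and let $\cU$ be defined by $x_1\cdots x_r\ep t\ne0$, where $r\ge0$.
Let $n_1,\ldots,n_r\ge1$. Let $a$ be a Witt vector with components $a_h=u_h/x^{\lfloor n/p^h\rfloor}$, where $u_h\in\mo(\cX)$,
and let $\omega=\sum\omega_idx_i$ be its form relative to $S$.
For $\varphi\in\mo(X)$, let $\mk$ be the extension by zero of $\ml(A)$ from $\cU$, where
\begin{equation}
\label{family}
A=[1/\ep]\bigl(a-V^{s-1}[\varphi/t]\bigr)=[1/\ep]a-V^{s-1}[\varphi/\ep^qt].
\end{equation}

Let $z\in\cX-\cU$ be a point at which $x_1,\ldots,x_r$ vanish.
Let $\beta\colon\cY\to\cX$ be proper, birational and an isomorphism over $\cU$, with $\cY$ normal.
Let $\kappa$ be a local equation of an effective Cartier divisor on $\cY$, and let $\Theta\subset\{1,\ldots,d\}$.
We call a rational function on a scheme over $\cX$ \emph{small} if it is regular and vanishes at every point above $z$.

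\begin{prop}
\label{criterion}
Assume that $\kappa/t$ and the $\kappa\omega_i$ for $i\in\Theta$ are regular, and that one of the following holds.
\begin{enumerate}
\item $\ep^q\kappa$ and $\ep^q\kappa^2/x^n$ are small, and so is
$\sigma_i=\ep^q\kappa^2/(x^nx_i^{e_i})$ for every $i\in\Theta$ with $i\le r$.
\item $r=1$, $p=n_1=2$, $\Theta=\{1,\ldots,d\}$, $u_1(z)=0$, and $\kappa/x_1^2$ is regular.
\end{enumerate}
Put $\ell=\kappa\sum_{i\in\Theta}(\omega_i-\partial_i\varphi/t)dx_i$ in case \textup{(i)}.
In case \textup{(ii)}, add to this the term $\ep^{q/2}\kappa\sqrt{a_0}\,\dlog x_1$.
If $\ell$ has no zero on $\cY_z$, then $\cX\to S$ is universally locally acyclic at $z$ relatively to $\mk$.
\end{prop}

\begin{proof}
Put $\hk=\ep^q\kappa$ and $g_h=\ep^{q/p^h}x^{\lfloor n/p^h\rfloor}$.
Then $[1/\ep]a=\sum_hV^{s-1-h}[u_h/g_h]$, and $g_h^{p^h}$ divides $g_0$.
For $i\in\Theta$ with $i\le r$, put $\eta_i=\hk/x_i$.
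In both cases $\sigma_i$ is regular near $\cY_z$, and
\begin{equation}
\label{smalls}
\hk,\qquad\hk^2/g_0,\qquad\hk\eta_i/g_0=x_i^{e_i-1}\sigma_i
\end{equation}
are small. On a normal scheme, a function whose square is small is itself small.
Hence $\eta_i$ is small. For the same reason, estimates for terms involving $\eta_i^2$ imply those for $\eta_i\eta_{i'}$.

\emph{The dilatation.}
Let $\mathbf V\to\cY$ be the direct sum of copies, indexed by $\Theta$, of the line bundle with local basis $\hk$.
Let $v_i$ be its local coordinates, and put $v_i=0$ for $i\notin\Theta$.
The functions $x_i+\hk v_i$ define a morphism $\mathbf V\to\A^d$.
The scheme $\mathbf V\times_{\A^d}X$ is \'etale over $\mathbf V$.
Over the divisor $\hk=0$ it has an open and closed part given by the diagonal of $X\times_{\A^d}X$.
Let $P$ be obtained by removing the rest of this divisor.
The zero section lifts to a section $e$ of $\pi\colon P\to\cY$, and the projections to $X$ and $S$ define $m\colon P\to\cX$.
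Condition (i) of Lemma \ref{retract} holds, and $P_z=\mathbf V_z$.

We omit $\pi^*\beta^*$ from the notation. We may shrink $P$ around $P_z$, and correspondingly $\cX$ around $z$.
Since $m^*x_i=x_i(1+\eta_iv_i)$ for $i\in\Theta$ with $i\le r$, the inverse images of $\cU$ by $m$ and $\beta\pi$ then agree.
It suffices to show that $m^*A-A$ is regular along $P_z$, and that its restriction to $(P_z)_{\mathrm{red}}$ is
\begin{equation}
\label{phase}
V^{s-1}\Bigl[\kappa\sum_i(\omega_i-\partial_i\varphi/t)v_i+cv_1^2\Bigr],
\end{equation}
where $c=0$ in case (i) and $c=u_0\sigma_1$ in case (ii).
Indeed, for $p=2$ we have $\ml(cv_1^2)\simeq\ml(\sqrt c\,v_1)$, so Lemma \ref{retract} applies to
$\mh=\ml(m^*A-A)$ with the linear form $\ell$.

\emph{The expansion} (compare \cite{as1}).
For a regular function $u$ on $\cX$ we have $m^*u\equiv u+\hk\sum_iv_i\partial_iu$ modulo $\hk^2$.
This accounts for the term of (\ref{phase}) involving $\varphi$. Put
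\[
\delta_h=g_h\bigl(m^*(u_h/g_h)-u_h/g_h\bigr),\qquad
\delta_h^0=g_h\hk\sum_iv_i\partial_i(u_h/g_h).
\]
Expanding the powers of $1+\eta_iv_i$, we get
\begin{equation}
\label{ideals}
\delta_h\in(\hk,\ u_h\eta_i),\qquad\delta_h-\delta_h^0\in(\hk^2,\ \hk\eta_i,\ u_h\eta_i\eta_{i'}).
\end{equation}
The successive components of the Witt vector $[u+\delta]-[u]$ are integral polynomials
$Q_0,Q_1,\ldots$ in $u$ and $\delta$, divisible by $\delta$.
Comparison of ghost components gives $Q_l\equiv u^{p^l-1}\delta$ modulo $\delta^2$.
The contribution of $[u_h/g_h]$ to $m^*A-A$ has components $Q_l(u_h,\delta_h)/g_h^{p^l}$ for $0\le l\le h$,
of which the one with $l=h$ is in the last position.

Let $h\ge1$. We claim that $u_h^2\eta_i^2/g_h^{p^h}$ is small.
It is a multiple of $u_h^2\sigma_i$, since $p^h\lfloor n_i/p^h\rfloor\le n_i-1$ when $p\nmid n_i$.
This settles case (i), and also case (ii) for $h=1$. In case (ii) with $h\ge2$, it is a multiple of $x_1^2\sigma_1$.
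By (\ref{smalls}) and (\ref{ideals}), it follows that $\delta_h^2/g_h^{p^h}$ and
$(Q_h-u_h^{p^h-1}\delta_h^0)/g_h^{p^h}$ are small.
For $l<h$, the square of $Q_l/g_h^{p^l}$ is a multiple of $\delta_h^2/g_h^{p^h}$, so $Q_l/g_h^{p^l}$ is small too.

Let $h=0$. In case (i) we claim that $u_0\eta_i^2/g_0$ is small, so that $(\delta_0-\delta_0^0)/g_0$ is small.
If $p\mid n_i$, this function is $u_0\sigma_i$.
If $p\nmid n_i$, the inequality used above shows that $\omega_i+n_ia_0/x_i$ is a multiple of $x^{-n}$.
Multiplying by $\kappa\eta_i$, we see that $\eta_i\cdot\kappa\omega_i+n_iu_0\eta_i^2/g_0$ is a multiple of $\hk\eta_i/g_0$.
The claim follows.
In case (ii) we have $(1+\eta_1v_1)^{-2}\equiv1+\eta_1^2v_1^2$ modulo $\eta_1^4$.
Hence $(\delta_0-\delta_0^0)/g_0-u_0\sigma_1v_1^2$ is small.

Finally, $\sum_hu_h^{p^h-1}\delta_h^0/g_h^{p^h}=\kappa\sum_i\omega_iv_i$.
Since $V^{s-1}[\,\cdot\,]$ is additive, $m^*A-A$ is the sum of (\ref{phase}) and of Witt vectors with small components.
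\end{proof}

\begin{prop}[Stationary phase]
\label{stationary}
Let $a\in W_s(\mo(X))$. Let $x$ be an isolated zero of $\omega(a)$, and let $\mu(a,x)$ be the length of the zero scheme at $x$.
For the extension by zero of $\ml([1/\ep]a)$ to $X\times\A^1$, over the $\ep$-line, we have
$N((x,0))=(-1)^d\mu(a,x)$.
\end{prop}

\begin{proof}
Write $N_a(x)$ for the left hand side.
Let $a$ vary in a family over an affine space $B$, and take $S=B\times\A^1$.
Proposition \ref{criterion} (i), with $r=0$, $\kappa=t=1$ and $\varphi=0$, gives universal local acyclicity outside
$\{\ep=0,\ \omega=0\}$. By Proposition \ref{conserve}, $N_a(x)$ is the sum of the corresponding numbers for those zeros of
the geometric generic member which specialize to $x$.
The same is true of $\mu(a,x)$, since the zero scheme is flat over $B$ near an isolated zero.

Take coordinates centered at $x$. Put $\gamma_i=V^{s-1}[x_i^2/2]$ if $p\ne2$, and $\gamma_i=V^{s-2}[x_i]$ if $p=2$,
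so that $\omega(\gamma_i)=x_idx_i$.
Put $\gamma=\sum\gamma_i$ and $c=N_\gamma(x)$. The integer $c$ depends neither on $X$ nor on the algebraically closed base field.

If $\mu(a,x)=1$, consider the family $[\lambda]a+[1-\lambda]\gamma$.
Its form vanishes at $x$ for every $\lambda$, and the zero is simple for $\lambda=0,1$. Hence $N_a(x)=c$.

In general, consider the family $a+\sum_i(V^{s-1}[b_ix_i]+[\lambda_i]\gamma_i)$ over $\A^{2d}$.
Its form is $\omega+\sum_i(b_i+\lambda_i^qx_i)dx_i$.
Solving for the $b_i$ identifies the total zero scheme with $X\times\A^d$, on which the Jacobian determinant is generically nonzero.
So the generic member has only simple zeros, and $N_a(x)=c\,\mu(a,x)$.

To find $c$, take $a=V^{s-1}[-\varphi]$ with $\varphi=\sum x_i^{p+1}$.
Lemma \ref{laumon} for the constant sheaf, after the radicial base change $t=\ep^q$, gives $N_a(x)=(-1)^d\mu(a,x)$.
Hence $c=(-1)^d$.
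\end{proof}

\section{Characteristic cycle and canonical lifting}
\label{smain}

\subsection{Main theorem and its corollaries}

We return to a perfect field $k$ and to the notation of the introduction.

\begin{thm}
\label{main}
If $(X,U,\chi)$ is almost clean, then $CC(j_!\mf)=\Char^K(X,U,\chi)$.
In particular, $SS(j_!\mf)$ is the support of $\Char^K(X,U,\chi)$.
\end{thm}

The proof is given in Subsection \ref{ssproof}. We first draw the consequences.

\begin{cor}
\label{corconj}
If $(X,U,\chi)$ is clean, then $CC(j_!\mf)=\tau_D^!\Char^{\log}(X,U,\chi)$ in the group
$CH_d(\tau_D^{-1}(SS^{\log}(X,U,\chi)))$.
\end{cor}

\begin{proof}
Combine Proposition \ref{cleanac}, Theorem \ref{main}, and Theorem \ref{lifting} with $D'=D$.
\end{proof}

\begin{cor}
\label{corpartial}
Assume that $(X,U,\chi)$ is log-$D'$-clean and that $C=\tau_{D'}^{-1}(SS^{\log}_{D'}(X,U,\chi))$ has dimension $d$.
Then $CC(j_!\mf)=\tau_{D'}^!\Char^{\log}_{D'}(X,U,\chi)$ as cycles, and $SS(j_!\mf)=C$.
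\end{cor}

\begin{proof}
The first equality follows from the same three results.
The intersection defining $\tau_{D'}^!$ is proper, so every component of $C$ occurs with nonzero multiplicity.
\end{proof}

For a proper morphism $f\colon X'\to X$ of smooth schemes, let $f_!$ denote the Gysin pull-back followed by the push-forward along
$T^*X'\leftarrow T^*X\times_XX'\to T^*X$.

\begin{cor}
\label{corfinite}
Let $f\colon X'\to X$ be proper, birational, and an isomorphism outside finitely many closed points of $D$.
Assume that $X'$ is smooth, that $f^{-1}(D)$ has simple normal crossings, and that $(X',U,\chi)$ is almost clean.
Then $CC(j_!\mf)=f_!\Char^K(X',U,\chi)$ as cycles.
\end{cor}

\begin{proof}
Let $j'\colon U\to X'$ be the immersion, and let $C\subset T^*X$ be the image of $SS(j'_!\mf)$ under the above correspondence.
By the main theorem of \cite{abe}, we have $CC(Rf_*j'_!\mf)=f_!CC(j'_!\mf)$ in $CH_d(C)[1/p]$.
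The set $C$ lies in the union of $SS(j_!\mf)$ and finitely many fibers, so it has dimension $d$ and this is an equality of cycles.
Since $Rf_*j'_!\mf=j_!\mf$, Theorem \ref{main} gives the result.
\end{proof}

For $d=2$ such an $f$ always exists \cite[Theorem 4.1]{ka}. Thus Corollary \ref{corfinite} applies to all the sheaves
treated in \cite[Theorem 6.1]{ya1}.

\subsection{Proof of the main theorem}
\label{ssproof}

We may assume that $k$ is algebraically closed and that $\mf=\ml(a)|_U$ for an almost clean pair $(a,R)$.
Let $\mf_J$ be the extension by zero to $D_J$ of $\ml(a)|_{D_J-Z}$.
In the Grothendieck group we have $[j_!\mf]=\sum_{J\subset I_{\mathrm T}}(-1)^{|J|}[i_{J*}\mf_J]$.
It therefore suffices to prove, when $D=Z$ is the support of $R$, that
\begin{equation}
\label{goal}
CC(j_!\mf)=(-1)^d\Lim(\omega^\sharp).
\end{equation}
This is a local assertion, and it is clear on $U$.

Near a point satisfying (C), the ramification is non-degenerate of total dimension $2$, and the characteristic form
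is given by $\omega^\sharp$. Let $L$ be the line bundle which it spans over $D_i^\sharp$.
By \cite[Theorem 7.14]{sa} and \cite[Corollary 2.13, Theorem 3.1]{ya0}, we have
$CC(j_!\mf)=(-1)^d([T^*_XX]+2[L])$ there.
The computation in Lemma \ref{perturb} (ii), with $Y=X$ and $\rho=x_i^2$, then gives (\ref{goal}) near this point.

We may thus work in an adapted neighborhood of a point satisfying (A) or (B).
By Lemma \ref{perturb} (i) and the properness of $\nu$, we can shrink $X$ so that the following holds.
There is an open subscheme $T\subset X\times\A^1$ containing $X\times\{0,1\}$ over which
$\rho(\omega+\lambda\omega')$ has no zero above $Z$. Here $\lambda$ is the coordinate of $\A^1$.
We call an index $b$ exceptional if $E_b$ is the proper transform of an exceptional component.
If $p\ne2$, there is no such index and $\lambda$ plays no role.

\medskip
\emph{Step 1: choice of a function.}
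Let $C\subset T^*X$ be the union of the following closed conical subsets of dimension $\le d$:
\begin{itemize}
\item $SS(j_!\mf)$, which contains the zero section;
\item the sets $C_b$ of Lemma \ref{perturb} (iii), for $b$ not exceptional;
\item the images of $L_b(0)$ and $L_b(\omega')$, for $b$ exceptional;
\item the closure of the union of the planes $\Pi_x$ of Lemma \ref{lowcond} with $n_i=1$.
\end{itemize}
The planes in the last item lie in a bundle of rank $2$ over the locus $x_i=w=0$, $dx_i\wedge dw\ne0$, which has codimension $2$.
Both sides of (\ref{goal}), and also $\Lim(\omega)$, are supported on $C$.

Fix a $d$-dimensional component $C_0$ of $C$. We compare its multiplicities in the two sides.
The generic point of an exceptional component does not satisfy (A), so it satisfies (C) by Lemma \ref{lowcond}.
We may therefore assume that the image of $C_0$ in $X$ is not an exceptional component.
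Then $C_0$ has the same multiplicity in $\Lim(\omega^\sharp)$ and in $\Lim(\omega)$, by Lemma \ref{perturb}.

Choose a closed point $\xi\in C_0$, above $x_0\in X$, which lies on no other component of $C$.
By Lemma \ref{test}, after shrinking $X$ around $x_0$, there is $\varphi$ such that $\varphi(x_0)=0$ and $d\varphi$ meets $C$ exactly at $\xi$.
Since $(C_0,d\varphi)_{T^*X,x_0}>0$, it suffices to prove
\begin{equation}
\label{goal2}
(CC(j_!\mf),d\varphi)_{T^*X,x_0}=(-1)^d(\Lim(\omega),d\varphi)_{T^*X,x_0}.
\end{equation}

Let $G\subset X\times\A^1$ be the inverse image of the support of $\Gamma(\omega)$ by $(x,t)\mapsto(d\varphi(x),t)$.
Its fiber at $t=0$ is contained in $\{x_0\}$, so $G$ is quasi-finite over $\A^1$ near $(x_0,0)$.
Since $\rho$ vanishes above $Z$, the part of $G$ where $t\ne0$ lies over $U$. It is the zero locus of $\omega-d\varphi/t$.
Let $k'$ be an algebraic closure of the fraction field of $\A^1_{(0)}$, and let $y_1,\ldots,y_m\in U(k')$ be the points
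of $G$ which specialize to $x_0$. Put $a'=a-V^{s-1}[\varphi/t]$ over $k'$.
Intersection with $d\varphi$ commutes with intersection with $t=0$, so
\begin{equation}
\label{count}
(\Lim(\omega),d\varphi)_{T^*X,x_0}=\sum_{l=1}^m\mu(a',y_l).
\end{equation}

\medskip
\emph{Step 2: local acyclicity.}
Let $S=\Spec k[\ep,t]$, and let $\mk$ be the sheaf on $\cX=X\times S$ defined by (\ref{family}).
Put $z_0=(x_0,0,0)$, $z_1=(x_0,1,0)$ and
\[
\Sigma=\{x=x_0,\ t=0\}\cup\{\ep=0,\ (x,t)\in G\}.
\]
Near $z_0$ and $z_1$, the set $\Sigma$ is quasi-finite over $S$.
We claim that, near these two points, $\cX\to S$ is universally locally acyclic relatively to $\mk$ outside $\Sigma$.

If $p=2$, put $\lambda=\ep^{q/2}$ and restrict to the open subset of $\cX$ where $(x,\lambda)\in T$ and where
$(d\varphi(x),\lambda)$ is not in the image of $L_b(\lambda\omega')$ for any exceptional $b$.
By the choice of $\xi$, this subset contains $z_0$ and $z_1$.

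The claim is clear on $\cU$. Let $z=(x,\ep,t)\notin\cU$, and remove the components of $D$ not containing $x$.
Let $\cY$ be the normalized blow-up of $Y\times S$ along the ideal $(\rho,t)$.
Locally on $\cY$ write $\rho=\varpi\rho'$ and $t=\varpi t'$, where $\rho'$ and $t'$ have no common zero.
Put $\kappa=\varpi\rho't'$ and $\Theta=\{1,\ldots,d\}$.
Then $\kappa\omega=t'\rho\omega$ and $\kappa/t=\rho'$ are regular. There are three cases.

Suppose $x\in U$. Then Proposition \ref{criterion} (i) applies with $r=0$, and $\ell$ is a unit times $t\omega-d\varphi$.
Assume that $\ell$ vanishes. If $t=0$, then $d\varphi(x)=0\in C$, so $x=x_0$.
If $t\ne0$, then $\ep=0$ and $(x,t)\in G$. In both cases $z\in\Sigma$.

Suppose that $x$ satisfies (A), or that it does not and $R=2D_i$ near $x$.
In the first situation Proposition \ref{criterion} (i) applies.
In the second, Proposition \ref{criterion} (ii) applies: $\rho/x_i^2$ is regular by (\ref{adapted}), and $u_1(x)=0$
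by Lemma \ref{lowcond} or by (C). In both situations, above $z$ we have
\[
\ell=t'\cdot\rho(\omega+\lambda\omega')-\rho'\,d\varphi .
\]
Assume that $\ell$ vanishes at a point of $\cY_z$. As $\rho(\omega+\lambda\omega')\ne0$, we have $\rho'\ne0$ there.
Since $\rho=0$, it follows that $\varpi=0$ and hence $t=0$.
Moreover $(d\varphi(x),\lambda)$ is in the image of some $L_b(\lambda\omega')$.
This $b$ is not exceptional, so $d\varphi(x)\in C_b$ and $x=x_0$. Thus $z\in\Sigma$.

In the remaining case, $x$ is as in Lemma \ref{lowcond} with $n_i=1$.
We repeat the construction of $\cY$ and $\kappa$ with $X$ and $x_i$ in place of $Y$ and $\rho$, and we omit $i$ from $\Theta$.
Proposition \ref{criterion} (i) applies, and by (\ref{low}) we have $\ell\equiv t'dw-\rho'd\varphi$ modulo $dx_i$ above $z$.
If $\ell$ vanishes at a point, then as before $t=0$, and $d\varphi(x)\in\Pi_x\subset C$.
Again $z\in\Sigma$. The claim is proved.

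\medskip
\emph{Step 3: moving $\ep$ from $1$ to $0$.}
Proposition \ref{conserve} (i) for the generic point of the line $\ep=1$, together with Lemma \ref{laumon}, gives
\[
N(z_1)=(CC(j_!\mf),d\varphi)_{T^*X,x_0}.
\]
The sheaf $\mk$ vanishes over the line $t=0$, and $\Sigma$ has a single point $z'$ over the generic point of this line.
Proposition \ref{conserve} (ii), applied at $z_1$ and at $z_0$, gives
\[
N(z_1)=N(z')=N(z_0).
\]
The sheaf $\mk$ also vanishes over the line $\ep=0$. The points of $\Sigma_{(z_0)}$ over its geometric generic point are
$y_1,\ldots,y_m$. By Proposition \ref{conserve} (ii), and Proposition \ref{stationary} over $k'$, we get
\[
N(z_0)=(-1)^d\sum_{l=1}^m\mu(a',y_l).
\]
These three equalities and (\ref{count}) give (\ref{goal2}). This completes the proof of Theorem \ref{main}. \qed

\subsection{Examples}

Let $k$ be algebraically closed. The first example is a family of non-clean sheaves to which Theorem \ref{main} applies.
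It also shows that the characteristic cycle on a clean model does not determine $CC(j_!\mf)$ in dimension $3$.

\begin{exa}
\label{exmodel}
Let $p\ne2$, $X=\Spec k[x,y,z]$ and $D=(x=0)$. For $c\in k$, let
\[
\mf_c=\ml\bigl((y^{2p+1}+x^pz+cx^2y^{2p-2})/x^{3p}\bigr).
\]
Then $R_\chi=3pD$, the sheaf is not clean along the line $x=y=0$, and
\[
x^{3p}\omega=2cxy^{2p-2}dx+(y^{2p}-2cx^2y^{2p-3})dy+x^pdz .
\]
Since $\pole_v(\omega)\ge2p\,v(x)$ and $4p>3p+2$, condition (A) holds on all of $D$.
The ideal generated by these coefficients has the same integral closure as $(x,y^2)^p$.
So $Y$ is the weighted blow-up with weights $(2,1)$, and $E=3p\tilde D+4pE_1$, where $\tilde D$ is the proper transform of $D$.
Over $E_1$ the line bundle is spanned by $2cw\,dx+dy+w^pdz$, where $w=x/y^2$.
In the fiber coordinates $(\xi,\eta,\zeta)$, we obtain
\[
-CC(j_!\mf_c)=[T^*_XX]+3p\,[x=\xi=\zeta=0]+4p\,[x=y=0,\ \xi^p=(2c)^p\eta^{p-1}\zeta].
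\]
This cycle determines $c$.

Now let $X'\to X$ be a smooth toric modification in the variables $x,y$, an isomorphism over $U$,
on which $(x^p,y^{2p+1})$ is locally generated by a monomial $M$.
Let $D'$ be the reduced inverse image of $D$, and let $R'$ be the divisor of $x^{3p}/M$.
If $x$ and $y$ have orders $\alpha\ge1$ and $\beta\ge0$ along a component of $D'$, then $x^2y^{2p-2}/M$ has order
\[
\max\{2\beta+(p-2)(2\beta-\alpha),\ \beta+2(\alpha-2\beta)\}\ge2 .
\]
Thus the part of $\omega$ which depends on $c$ lies in $\Omega^1_{X'}(\log D')(R'-2D')\subset\Omega^1_{X'}(R'-D')$.
The remaining part $x^{-3p}(y^{2p+1}\dlog y+x^pdz)$ has no zero along $D'$ as a section of $\Omega^1_{X'}(\log D')(R')$.
Hence $\mf_c$ is clean on $X'$.
For the same reason the blow-up, the polar divisor and the line bundles $L_b(0)$ attached to $X'$ do not depend on $c$.
By Theorem \ref{main}, neither does the characteristic cycle on $X'$.
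\end{exa}

\begin{exa}
\label{exomega}
Let $X=\mathbf P^2$ and $U=\Spec k[y,z]$, and let $n>p$ be prime to $p$.
The sheaves $\ml(y^n)$ and $\ml(y^n+z^p)$ have the same Swan conductor divisor $nD$ and the same form $\omega$.
They are clean outside the point $o\in D$ where $y/z=0$, so their characteristic cycles agree outside $T^*_oX$.
Their Euler characteristics with compact support are $1-n$ and $0$.
By the index formula \cite[Theorem 7.13]{sa}, the multiplicities of $T^*_oX$ differ by $n-1$.
So no formula involving only $R_\chi$ and $\omega$ can hold for all rank one sheaves.
\end{exa}

\end{document}
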